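\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\F{{\mathbf F}}
\def\PP{{\mathbf P}}
\def\Gal{\mathrm{Gal}}
\def\Spec{\mathrm{Spec}\,}
\def\GL{\mathrm{GL}}
\def\PGL{\mathrm{PGL}}
\def\SL{\mathrm{SL}}
\def\SU{\mathrm{SU}}
\def\Sp{\mathrm{Sp}}
\def\St{\mathrm{St}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\title[Frobenius elements and restricted ramification]
{Frobenius elements of full order and number fields unramified
outside two primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a finite set of at least two primes and $G_S$ the Galois
group of the maximal extension of $\Q$ unramified outside $S$ and
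$\infty$. Chenevier and Clozel proved that the decomposition group in
$G_S$ of a prime $p\in S$ is the whole absolute Galois group of
$\Q_p$. In this paper we determine the decomposition groups of all
the other primes: for every $\ell\notin S$, a Frobenius element at
$\ell$ generates a copy of $\hat{\Z}$. Equivalently, every finite
field of characteristic $\ell$ is a residue field of a number field
unramified outside $S$. These fields are obtained from torsion points
on jacobians of cyclic covers of the projective line.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a finite set of primes and $\Q_S\subset\bar{\Q}$ the
maximal extension of $\Q$ that is unramified outside $S$ and
$\infty$. Put $G_S=\Gal(\Q_S/\Q)$. Each prime $\ell$ gives a
homomorphism
$$\Gal(\bar{\Q}_\ell/\Q_\ell)\to G_S,$$
defined up to conjugacy, and it is a basic problem in the theory of
restricted ramification to find its kernel. Assuming that
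$\#(S)\ge 2$, Chenevier and Clozel \cite{CC} proved that this
homomorphism is injective for every $\ell\in S$. Their proof, which
builds on \cite{Chenevier}, uses Galois representations attached to
automorphic forms with prescribed ramification at $\ell$. It shows in
particular that every positive integer divides the order of $G_S$,
which answers a question raised in \cite[Ch.~I, \S 4]{Milne}. A
general account of the groups $G_S$ may be found in
\cite[Ch.~X]{NSW}.

When $\ell\notin S$, the homomorphism factors through
$\Gal(\bar{\F}_\ell/\F_\ell)=\hat{\Z}$, and the question is whether
$\hat{\Z}$ embeds in $G_S$. Roots of unity show that the order of a
Frobenius element is divisible by $p^\infty$ for each $p\in S$, but
they contribute only a finite factor prime to $S$. The realization of
local extensions at primes outside $S$ was studied by Ivanov
\cite{Ivanov} for certain infinite sets $S$ of positive density. As
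far as we know, the injectivity of $\hat{\Z}\to G_S$ has not been
established for any finite $S$ and any $\ell\notin S$. We prove it
here for all $\ell\notin S$, under the same assumption
$\#(S)\ge 2$ as in \cite{CC}.

Jacobians of cyclic covers of the line have large monodromy, so over
a large finite field many of them have torsion points on which the
order of Frobenius is divisible by a given integer. The difficulty is
to find such a cover that lifts to $\Q_S$ with good reduction outside
$S$. We show that over suitable finite fields {\sl almost every}
configuration of branch points has a lifting of this kind. The
liftings are built by extracting roots and changing coordinates, as
in the work of Anderson and Ihara \cite{AI} on higher circular units.
A positivity argument shows that a certain set of liftable
configurations is almost invariant under a few projective
transformations, and an expansion property of $\SL_2$ then forces
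this set to be almost everything.

\begin{rem}
No automorphic forms are used. Both halves of the argument need two
primes in $S$, and we prove nothing about the case $\#(S)=1$.
\end{rem}

\section{Main result}
\label{mainr}

In what follows $\ell$ is a prime that does not belong to $S$. We fix
a place of $\bar{\Q}$ above $\ell$ and identify its residue field
with $\bar{\F}_\ell$. The word {\sl reduction} refers to this place,
unless another one is named.

\begin{thm}
\label{main}
Let $S$ be a finite set of primes with $\#(S)\ge 2$ and let
$\ell\notin S$ be a prime. Then for every positive integer $N$ there
exists a number field $L$, unramified outside $S$ and $\infty$, with a
prime above $\ell$ whose residue degree is divisible by $N$. In other
words, a Frobenius element at $\ell$ topologically generates a
subgroup of $G_S$ isomorphic to $\hat{\Z}$.
\end{thm}

\begin{rem}
\label{two}
The field $\Q_S$ grows with $S$, so it suffices to prove Theorem
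\ref{main} when $S$ consists of exactly two primes. At least one of
them is odd.
\end{rem}

\begin{defn}
A finite subset of $\PP^1(\Q_S)$ is called {\sl separated} if its
points remain distinct modulo every prime of $\Q_S$ that does not lie
above $S$. A finite subset of $\PP^1(\bar{\F}_\ell)$ is called
{\sl liftable} if some element of $\PGL_2(\bar{\F}_\ell)$ carries it
onto the reduction of a separated set.
\end{defn}

We will deduce Theorem \ref{main} from the following approximation
statement.

\begin{thm}
\label{main2}
Suppose $S=\{p,p'\}$, where $p$ is odd and $p'\ne p$. Let $n$ be a
positive integer and let $\varepsilon>0$. Then there exist arbitrarily
large finite fields $F\subset\bar{\F}_\ell$ with the following
properties:
\begin{enumerate}
\item[(i)] $F$ contains all $p$th roots of unity;
\item[(ii)] the proportion of $(x_1,\dots,x_n)\in\PP^1(F)^n$ for
which the set $\{x_1,\dots,x_n\}$ is liftable is at least
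$1-\varepsilon$.
\end{enumerate}
\end{thm}

\begin{ex}
Let $S=\{2,3\}$ and $\ell=5$. In an abelian extension of $\Q$ with
discriminant $\pm 2^a3^b$, the residue degree of $5$ has no prime
factor other than $2$ and $3$. By Theorem \ref{main}, every field
$\F_{5^N}$ is nevertheless a residue field of some number field with
discriminant of this form. (Take a Galois extension in which a
Frobenius element $\varphi$ has order divisible by $N$, and pass to
the fixed field of $\varphi^N$.) For this $S$ the proof uses points of
order $3$ on hyperelliptic jacobians.
\end{ex}

In Section \ref{covers} we show that Theorem \ref{main2} implies
Theorem \ref{main}. The proof of Theorem \ref{main2} occupies Sections
\ref{pmain2} and \ref{expand}.

\section{Transvections, cyclic covers and Frobenius elements}
\label{covers}

Let $r$ be an odd prime and $V$ a finite-dimensional
$\bar{\F}_r$-vector space. A {\sl transvection} is an element
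$\tau\in\SL(V)$ such that $\tau-1$ has rank $1$. The line
$(\tau-1)V$ is called its {\sl center}.

\begin{thm}
\label{WZS}
Suppose that $\dim V\ge 3$ and that $H\subset\SL(V)$ is a finite
irreducible subgroup generated by transvections. Then there exist a
finite subfield $\Lambda_0\subset\bar{\F}_r$ and a $\Lambda_0$-form
$V_0$ of $V$ such that $H$ is either $\SL(V_0)$, or the group
$\Sp(V_0)$ or $\SU(V_0)$ of a non-degenerate alternating or hermitian
form on $V_0$.
\end{thm}

\begin{proof}
This is a theorem of Wagner \cite{Wagner} and of Zalesskii and
Serezhkin \cite{ZS}.
\end{proof}

\begin{lem}
\label{coset}
Let $H$ be as in Theorem \ref{WZS} and let $N$ be a positive integer
with $\dim V\ge 2N+2$. If $\varphi\in\GL(V)$ has finite order and
normalizes $H$, then the coset $H\varphi$ contains an element whose
order is divisible by $N$.
\end{lem}

\begin{proof}
The centers of the transvections in $H$ are the lines spanned by the
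nonzero vectors of $V_0$, which are required to be isotropic in the
unitary case. Let us call an ordered $N$-tuple of linearly independent
centers a {\sl frame} if either $H=\SL(V_0)$ or these centers are
pairwise orthogonal. Frames exist, since $\dim V\ge 2N$. In the
symplectic and unitary cases two transvections in $H$ commute exactly
when their centers are orthogonal. Hence in all cases $\varphi$ sends
frames to frames.

The group $H$ is transitive on frames. This is clear for $\SL(V_0)$,
and for $\Sp(V_0)$ it follows from Witt's theorem. In the unitary case
Witt's theorem provides a unitary transformation. Its determinant may
be corrected by a unitary reflection in a non-isotropic vector
orthogonal to the frame, and such a vector exists because
$\dim V>2N$.

It follows that some element of $H\varphi$ permutes the $N$ lines of a
frame cyclically. Its order is divisible by $N$.
\end{proof}

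Now let $d<r$ be two primes different from $\ell$, let
$\zeta\in\bar{\Q}$ be a primitive $d$th root of unity, and put
$R=\Z[\zeta,1/dr]$. Let $n\ge 5$ be odd. We write $U$ for the
$R$-scheme of $n$-tuples $(a_1,\dots,a_n)$ such that $a_1=0$, $a_2=1$
and $a_i-a_j$ is invertible whenever $i\ne j$. Adding the point
$\infty$ identifies $U$ with the moduli space $M_{0,n+1}$. Let
$\pi:C\to U$ be the family of smooth projective curves with affine
equation
$$y^d=\prod_{i=1}^n(x-a_i)^{(-1)^{i+1}}.$$
These are cyclic covers of $\PP^1$ that are totally ramified over
$a_1,\dots,a_n,\infty$ and unramified elsewhere.

Choose a primitive $d$th root of unity $\xi\in\bar{\F}_r$ and put
$\Lambda=\F_r(\xi)$. Let $\mathcal V\subset R^1\pi_*\Lambda$ be the
direct summand on which the automorphism $y\mapsto\zeta y$ acts as
$\xi$. It is a lisse sheaf on $U$. We write $V$ for its stalk at a
geometric point of $U_{\bar{\F}_\ell}$, with scalars extended to
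$\bar{\F}_r$, and $\Gamma\subset\GL(V)$ for the image of
$\pi_1(U_{\bar{\F}_\ell})$. The group $\Gamma$ is finite.

\begin{lem}
\label{monodromy}
The space $V$ has dimension $n-1$, and the subgroup generated by the
transvections in $\Gamma$ is irreducible.
\end{lem}

\begin{proof}
The scheme $U$ is the complement of a relative normal crossings
divisor in a smooth proper $R$-scheme \cite{Knudsen}. Since $R$ is
regular with fraction field of characteristic zero, $\mathcal V$ is
tamely ramified along this divisor. By the specialization theorem for
tame fundamental groups \cite[Exp.~XIII, \S 2]{SGA1}, we may compute
$\Gamma$ over $\C$.

The fundamental group of $\C\setminus\{a_1,\dots,a_n\}$ is free on
standard loops $s_1,\dots,s_n$. The points of $C$ above
$a_1,\dots,a_n,\infty$ are fixed by $y\mapsto\zeta y$, so removing
them does not change the $\xi$-eigenspace of $H^1$. Therefore $V$ is
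the first cohomology of this free group with coefficients in a
character $s_i\mapsto t_i$, where $t_i\in\{\xi,\xi^{-1}\}$ and
$t_it_{i+1}=1$. A cocycle $c$ is determined by arbitrary values
$c_i=c(s_i)$. Hence $V$ is the quotient of $\bar{\F}_r^{\,n}$ by the
line spanned by $(1-t_1,\dots,1-t_n)$.

For $1\le i\le n-1$, the Dehn twist around $\{a_i,a_{i+1}\}$
conjugates $s_i$ and $s_{i+1}$ by $s_is_{i+1}$ and fixes the other
generators. It acts on cocycles by
$$\tau_i(c)=c+\phi_i(c)v_i,$$
where
$$\phi_i(c)=c_i+t_ic_{i+1},\qquad
v_i=(1-t_i)\mathbf e_i+(1-t_{i+1})\mathbf e_{i+1}$$
and $\mathbf e_1,\dots,\mathbf e_n$ is the standard basis. The linear
forms $\phi_i$ are well defined on $V$. We have
$$\phi_i(v_{i+1})=t_i(1-t_{i+1})\ne 0,\qquad
\phi_{i+1}(v_i)=1-t_{i+1}\ne 0,$$
and $\phi_i(v_j)=0$ if $|i-j|\ne 1$. In particular, $\tau_i$ is a
transvection. Two liftings of a Dehn twist to the cover differ by a
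deck transformation, so $\Gamma$ contains the product of $\tau_i$ and
a $d$th root of unity. It therefore contains the transvection
$\tau_i^d:c\mapsto c+d\,\phi_i(c)v_i$.

The matrix $(\phi_i(v_j))$ is tridiagonal of even size, with zero
diagonal and nonzero entries next to the diagonal. Such a matrix is
invertible. So the $v_i$ form a basis of $V$ and the $\phi_i$ form a
basis of the dual space. A nonzero subspace that is stable under all
the $\tau_i^d$ is not killed by some $\phi_i$, and thus contains
$v_i$. It then contains the neighbors of $v_i$, and so coincides with
$V$.
\end{proof}

\begin{rem}
For $d=2$ the group $\Gamma$ is known to be the full symplectic group,
by work of A'Campo and of J.-K.~Yu. See \cite{AP} for this and for an
analogue with $d=3$. The weaker Lemma \ref{monodromy} is all that we
need.
\end{rem}

\begin{proof}[Proof of Theorem \ref{main}, assuming Theorem \ref{main2}]
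By Remark \ref{two} we may assume that $S=\{d,r\}$ with $d<r$. Put
$p=d$ if $d$ is odd and $p=r$ if $d=2$. In both cases $p$ is odd, and
the fields $F$ of Theorem \ref{main2} contain the reduction of
$\zeta$. We may assume that $N\ge 2$. Let us put $n=2N+3$ and consider
$U$, $\mathcal V$ and $\Gamma$ as above.

Let $F\subset\bar{\F}_\ell$ be a finite field containing the reduction
of $\zeta$. The image of $\pi_1(U_F)$ in $\GL(V)$ is a finite group
that normalizes $\Gamma$. Hence it normalizes the subgroup $H$
generated by the transvections in $\Gamma$. The Frobenius elements of
the points of $U(F)$ lie in a single coset $\Gamma\varphi$. By Lemmas
\ref{monodromy} and \ref{coset}, this coset contains an element $h$ of
order divisible by $N$. By the Chebotarev density theorem
\cite[\S 9.7]{KS}, the proportion of points of $U(F)$ whose Frobenius
is conjugate to $h$ is at least
$$\frac{1}{\#(\Gamma)}-O\bigl(\#(F)^{-1/2}\bigr),$$
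where the implied constant does not depend on $F$.

The $(n+1)$-tuples of distinct points make up a proportion
$1-O(\#(F)^{-1})$ of $\PP^1(F)^{n+1}$. They map onto $U(F)$, and the
fibers are free orbits of $\PGL_2(F)$. Let us apply Theorem
\ref{main2} to $(n+1)$-tuples, with $\varepsilon=1/(2\#(\Gamma))$ and
with $F$ sufficiently large. We get a point
$a=(a_1,\dots,a_n)\in U(F)$ such that $\{a_1,\dots,a_n,\infty\}$ is
liftable and the Frobenius of $F$ acts on the stalk $\mathcal V_a$
with order divisible by $N$.

The cross-ratios of a separated set are units outside $S$.
Consequently $a$ is the reduction of a point
$\tilde a\in U(O_K[1/dr])$, where $K\subset\Q_S$ is a number field
containing $\zeta$ and $O_K$ is its ring of integers. The sheaf
$\tilde a^*\mathcal V$ is lisse on $\Spec O_K[1/dr]$. So it becomes
constant over a finite extension $L/K$ that is unramified outside $S$,
and we have $L\subset\Q_S$. Let $F_L\subset\bar{\F}_\ell$ be the
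residue field of $L$. Then $\Gal(\bar{\F}_\ell/FF_L)$ acts trivially
on $\mathcal V_a$. Hence $N$ divides $[FF_L:F]$, which in turn divides
$[F_L:\F_\ell]$.
\end{proof}

\section{Proof of Theorem \ref{main2}}
\label{pmain2}

In this section $S=\{p,p'\}$ with $p$ odd, and $\mu_k$ stands for the
group of $k$th roots of unity in $\bar{\F}_\ell$. We rely on the
following assertion about $\SL_2$.

\begin{lem}
\label{gap}
Let $E$ be a finite field. There exists a finite nonempty subset
$\Sigma\subset\SL_2(E[t])$ with the following property. Let $F=E(u)$
be a finite extension of $E$ of sufficiently large degree, and let
$\Sigma$ act on $\PP^1(F)$ through the substitution $t\mapsto u$. Then
the operator
$$T=\frac{1}{\#(\Sigma)}\sum_{\sigma\in\Sigma}\sigma$$
has $L^2$-norm at most $1/2$ on the space of functions
$\PP^1(F)\to\C$ with sum zero.
\end{lem}

We postpone the proof of Lemma \ref{gap} to Section \ref{expand}.

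\begin{rems}
\label{basic}
\begin{enumerate}
\item[(i)]
Liftability is preserved by $\PGL_2(\bar{\F}_\ell)$ and by passing to
subsets.
\item[(ii)]
The projective transformation that sends three points of a separated
set to $0,1,\infty$ has good reduction at all primes outside $S$. So a
set $A$ containing $0,1,\infty$ is liftable if and only if it is the
reduction of a set $\tilde A\subset\PP^1(\Q_S)$ containing
$0,1,\infty$ such that the differences of distinct elements of
$\tilde A\setminus\{\infty\}$ are units outside $S$.
\end{enumerate}
\end{rems}

The first part of the next lemma is the construction of \cite{AI}.

\begin{lem}
\label{roots}
Let $A$ be a liftable set containing $0,1,\infty$, and put
$A^*=A\setminus\{0,\infty\}$.
\begin{enumerate}
\item[(i)]
If $k$ is a power of a prime in $S$, then the preimage of $A$ under
$x\mapsto x^k$ is liftable.
\item[(ii)]
If all elements of $A^*$ have multiplicative order prime to $p$, and
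$m$ is a power of $p$, then $\{0,\infty\}\cup\mu_mA^*$ is liftable.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Take $\tilde A$ as in Remark \ref{basic}(ii). Its elements other
than $0,\infty$ are units outside $S$, so their $k$th roots lie in
$\Q_S$ and are again such units. Let $\alpha\ne\beta$ be two of these
roots. If $\alpha^k\ne\beta^k$, then $\alpha-\beta$ divides the unit
$\alpha^k-\beta^k$. Otherwise $\alpha-\beta=\alpha(1-\eta)$ for a
nontrivial $k$th root of unity $\eta$. In both cases $\alpha-\beta$ is
a unit outside $S$. Thus the preimage of $\tilde A$ is separated, and
its reduction is the preimage of $A$.

(ii) Choose a power $k$ of $p$ that is divisible by $m$ and congruent
to $1$ modulo the orders of all elements of $A^*$. Then $(\eta a)^k=a$
for all $\eta\in\mu_m$ and $a\in A^*$. Now apply (i).
\end{proof}

Let us fix some notation. Put
$\mathcal K=\F_\ell(\mu_p,\mu_{p'^\infty})$. This is a pro-$p'$
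extension of the finite field $\F_\ell(\mu_{pp'})$. Adjoining a new
$p$-power root of unity to the latter field gives an extension of
degree divisible by $p$. Therefore the $p$-primary part of
$\mathcal K^*$ is a finite group $\mu_m$, with $m\ge p$. We write
$$\chi:\mathcal K^*\to\mu_m$$
for the projection onto it. Since $p$ is odd, $\chi(-1)=1$. Put
$E=\F_\ell(\mu_m)$, so that $\mathcal K=E(\mu_{p'^\infty})$, and let
$\Sigma$ be the set attached to $E$ by Lemma \ref{gap}.

Let $a,b\in\PP^1(\mathcal K)$ be distinct, and let $z$ be a coordinate
with $z(a)=0$ and $z(b)=\infty$. We call the maps $z\mapsto\eta z$
with $\eta\in\mu_m$ the {\sl rotations about} $\{a,b\}$. This group of
maps depends only on the unordered pair $\{a,b\}$.

\begin{lem}
\label{words}
There exists a positive integer $c$, depending only on $m$, $E$ and
$\Sigma$, with the following property. For every
$u\in\mathcal K\setminus\{0,1\}$ and $\sigma\in\Sigma$, the matrix
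$\sigma(u)$ acts on $\PP^1$ as a product of at most $c$ rotations
about pairs of points of $\{0,1,\infty,u\}$.
\end{lem}

\begin{proof}
Let $\eta$ generate $\mu_m$ and let $w\in\{1,u\}$. The rotation
$x\mapsto\eta^{-1}x$ followed by the rotation $x\mapsto w+\eta(x-w)$
is the translation by $(1-\eta)w$. Conjugating it by rotations about
$\{0,\infty\}$, we get the translations by $\eta^i(1-\eta)w$. These
generate the translations by $Ew$, because $E=\F_\ell[\eta]$. The same
argument applies in the coordinate $1/x$. Let $x_+(\cdot)$ and
$x_-(\cdot)$ denote the upper and lower elementary matrices. We have
shown that for $b\in E$ the matrices
$$x_+(b),\quad x_-(b),\quad x_+(bt),\quad x_-(b/t)$$
become, at $t=u$, products of a bounded number of rotations.

It remains to check that the group generated by these matrices
contains $\SL_2(E[t])$. Put $\omega(y)=x_+(y)x_-(-1/y)x_+(y)$. The
group contains $\omega(t)\omega(1)^{-1}=\mathrm{diag}(t,t^{-1})$, and
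therefore $x_+(bt^i)$ for all $i$. Conjugation by $\omega(1)$ gives
all the $x_-(bt^i)$. Since $E[t]$ is Euclidean, $\SL_2(E[t])$ is
generated by elementary matrices.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let us put
$$M=m^n,\qquad \delta=\frac{\varepsilon}{8n^2c^2},\qquad
\Delta=\bigl\lceil (M/\delta)^2\bigr\rceil .$$

{\sl Step 1. An auxiliary configuration.}
By Lemma \ref{roots}(i) applied to $\{0,1,\infty\}$, every finite
subset of $\mu_{p'^\infty}$ is liftable. Let us color each pair
$\{a,b\}\subset\mu_{p'^\infty}$ by $\chi(a-b)=\chi(b-a)$. The six
cross-ratios of a quadruple of distinct points generate the same
extension of $E$, which we call the {\sl field of the quadruple}. Let
us color each quadruple by the prime-to-$p'$ part of the degree of its
field over $E$. This number divides $p'-1$, so both colorings use
finitely many colors.

By Ramsey's theorem, $\mu_{p'^\infty}$ has an infinite subset on which
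both colorings are constant. Let $A$ be a sufficiently large finite
part of this subset; in particular, $\#(A)>6\Delta+2$. Then:
\begin{enumerate}
\item[(a)] $A$ is liftable;
\item[(b)] every cross-ratio of four distinct points of $A$ is killed
by $\chi$;
\item[(c)] the fields of the quadruples in $A$ form a chain, in which
the relative degrees are powers of $p'$.
\end{enumerate}
Let $F$ be the largest field in this chain. We move three points of
$A$ to $0,1,\infty$ by a projective transformation. This preserves
(a), (b) and (c), and now $A\subset\PP^1(F)$. In particular, $F$ is as
large as we please. So we may assume that Lemma \ref{gap} applies to
$F$ and that $p'$ divides $[F:E]$. Let $F'\supset E$ be the subfield
with $[F:F']=p'$. The field of a quadruple in $A$ either equals $F$ or
lies in $F'$. Notice that $\mu_p\subset E\subset F$.

Let us consider the set
$$Y=\bigl\{(x_1,\dots,x_n)\in(\PP^1(F)\setminus A)^n \mid
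A\cup\{x_1,\dots,x_n\}\text{ is liftable}\bigr\}.$$
It suffices to prove that $Y$ has density at least $1-\varepsilon$ in
$\PP^1(F)^n$.

{\sl Step 2. Subsets of $Y$ that are invariant under rotations.}
For distinct $a,b\in A$, let $z_{ab}$ be a coordinate that takes the
value $0$ at $a$, the value $\infty$ at $b$ and the value $1$ at some
third point of $A$. By (b), the function $\chi\circ z_{ab}$ equals $1$
on $A\setminus\{a,b\}$ and does not depend on the third point. For
distinct $a,b,b'\in A$ the functions $z_{ab}z_{ba}$ and
$z_{ab}z_{bb'}/z_{ab'}$ are constant. Evaluating them at another point
of $A$, we see that these constants are killed by $\chi$. Hence there
are functions $\psi_a:\PP^1(F)\setminus A\to\mu_m$, one for each
$a\in A$, such that
$$\chi(z_{ab}(x))=\psi_a(x)/\psi_b(x).$$
For a tuple $x=(x_1,\dots,x_n)$ we write
$\psi_a(x)=(\psi_a(x_1),\dots,\psi_a(x_n))\in\mu_m^n$.

Let $G_{ab}\cong\mu_m^n$ be the group that acts on $\PP^1(F)^n$ by
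independent rotations about $\{a,b\}$ in the $n$ coordinates. Suppose
that $x\in Y$ and $\psi_a(x)=\psi_b(x)$. Then Lemma \ref{roots}(ii)
applies to $A\cup\{x_1,\dots,x_n\}$ in the coordinate $z_{ab}$. A
nontrivial rotation moves $x_i$ to a point where
$\chi\circ z_{ab}\ne 1$, and this point cannot belong to $A$.
Therefore the whole orbit $G_{ab}x$ lies in $Y$. It has $M$ elements,
and $x$ is the only one at which $\psi_a=\psi_b$. Let $Y_{ab}$ be the
union of all these orbits. It is a $G_{ab}$-invariant subset of $Y$,
and
\begin{equation}
\label{count}
\#(Y_{ab})=M\cdot\#\{x\in Y\mid\psi_a(x)=\psi_b(x)\}.
\end{equation}

Lemma \ref{roots}(ii), applied to $A$ itself, shows that
$(y,\dots,y)\in Y$ whenever $z_{ab}(y)\in\mu_m\setminus\{1\}$. So $Y$
is nonempty, and we may define
$$\delta_{ab}=\delta_{ba}=1-\frac{\#(Y_{ab})}{\#(Y)}\ge 0.$$
We say that $a$ and $b$ are {\sl adjacent} if $\delta_{ab}>\delta$.

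{\sl Step 3. Each point of $A$ is adjacent to at most $\Delta$ points.}
Let us equip $Y\times\mu_m^n$ with the uniform probability measure.
For $a\in A$, let $w_a$ be the function on this set whose value at
$(x,y)$ is $M-1$ if $\psi_a(x)=y$ and $-1$ otherwise. The average of
$w_a(x,y)w_b(x,y)$ over $y$ is $M-1$ if $\psi_a(x)=\psi_b(x)$ and $-1$
otherwise. By \eqref{count},
$$\langle w_a,w_a\rangle=M-1,\qquad
\langle w_a,w_b\rangle=-\delta_{ab}\le 0\quad(a\ne b).$$
Suppose that $a$ is adjacent to distinct points $b_1,\dots,b_k$. Then
$$0\le\Bigl\|\sqrt{k}\,w_a+\sum_{j=1}^k w_{b_j}\Bigr\|^2
\le 2k(M-1)-2k^{3/2}\delta .$$
This gives $k\le(M/\delta)^2\le\Delta$.

{\sl Step 4. Some quadruple of pairwise non-adjacent points has field
$F$.}
By Step 3, every subset of $A$ with more than $2\Delta+2$ elements
contains three pairwise non-adjacent points. Let us choose such a
triple in $A$ and a coordinate over $F$ in which it becomes
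$0,1,\infty$. If some point of $A\setminus\PP^1(F')$ is adjacent to
none of $0,1,\infty$, then we are done.

Otherwise $A'=A\cap\PP^1(F')$ has at least $\#(A)-3\Delta$ elements.
By the definition of $F$, there exists $a\in A\setminus A'$. At least
$\#(A)-4\Delta>2\Delta+2$ points of $A'$ are not adjacent to $a$, and
three of them are pairwise non-adjacent. Their cross-ratio with $a$
does not lie in $F'$, so this quadruple has field $F$.

After a change of coordinate over $F$, we may therefore assume that
$A$ contains pairwise non-adjacent points $0,1,\infty,u$ with
$F=E(u)$.

{\sl Step 5. The density of $Y$.}
Let $f$ be the characteristic function of $Y$ on $\PP^1(F)^n$, and let
$\|\cdot\|$ be the $L^2$-norm. Let $g$ be a rotation about a pair
$\{a,b\}\subset\{0,1,\infty,u\}$, acting in one of the $n$
coordinates. Both $Y$ and $gY$ contain $Y_{ab}$, and therefore
$$\|gf-f\|^2\le 2\delta_{ab}\|f\|^2\le 2\delta\|f\|^2 .$$
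Let $T_i$ be the operator $T$ of Lemma \ref{gap} acting in the $i$th
coordinate. By Lemma \ref{words},
$$\|T_if-f\|\le c\sqrt{2\delta}\,\|f\|.$$
Let $\Pi_i$ be the operator of averaging over the $i$th coordinate.
Then $T_i$ is the identity on the image of $\Pi_i$, and by Lemma
\ref{gap} it has norm at most $1/2$ on the kernel of $\Pi_i$. Hence
$\|f-\Pi_if\|\le 2\|f-T_if\|$. Since the $\Pi_i$ are orthogonal
projections,
$$\|f-\Pi_1\cdots\Pi_nf\|\le\sum_{i=1}^n\|f-\Pi_if\|
\le 2nc\sqrt{2\delta}\,\|f\| .$$
The function $\Pi_1\cdots\Pi_nf$ is constant and equal to the density
$\alpha$ of $Y$. So the square of the left-hand side is
$(1-\alpha)\|f\|^2$. As $f\ne 0$, we conclude that
$1-\alpha\le 8n^2c^2\delta=\varepsilon$.
\end{proof}

\section{Congruence subgroups and Steinberg representations}
\label{expand}

In this section we prove Lemma \ref{gap}. It is a weak form of
Selberg's property for function fields; much sharper estimates of this
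kind follow from the work of Drinfeld (see \cite{Morgenstern}). We
give an elementary proof by the method of Sarnak and Xue \cite{SX},
which compares a count of matrices in a congruence subgroup with the
multiplicity of an eigenvalue.

Let $e=\#(E)$, and let $|\cdot|$ be the absolute value on $E(t)$ such
that $|a|=e^{\deg a}$ for polynomials $a$. For a vector or a matrix,
$\|\cdot\|$ now denotes the largest absolute value of its entries. On
$\mathcal G=\SL_2(E[t])$ this norm is submultiplicative, and
$\|\gamma^{-1}\|=\|\gamma\|$. We choose a positive integer $D$ so
large that
$$B:=e^D\ge 32,\qquad \kappa:=4(2D+1)e^{4-D}\le B^{-9/10},$$
and put
$$\Sigma=\{\gamma\in\mathcal G\mid\|\gamma\|\le B\}.$$
Let $\nu$ be the uniform probability measure on $\Sigma$ and
$\nu^{*s}$ its $s$th convolution power. The constants implied by $\ll$
depend only on $e$ and $D$.

\begin{lem}
\label{decay}
We have $\nu^{*s}(\gamma)\le\kappa^s/\|\gamma\|$ for all $s\ge 1$ and
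$\gamma\in\mathcal G$.
\end{lem}

\begin{proof}
Let $v=(v_1,v_2)\in E[t]^2$ be nonzero and let $-j\le i\le j$. We
claim that there are at most $e^{i+j+2}$ primitive vectors
$w=(w_1,w_2)\in E[t]^2$ with
$$\|w\|=e^j,\qquad |w\cdot v|\le e^i\|v\| .$$
For $i=j$ this is clear. Suppose that $i<j$ and, say, $|v_1|=\|v\|$.
Then $|w_1+w_2v_2/v_1|\le e^i$. This forces $|w_2|=e^j$, and so
$|w_1/w_2+v_2/v_1|\le e^{i-j}$. Two distinct fractions $w_1/w_2$ of
this kind are at distance between $e^{-2j}$ and $e^{i-j}$. So they are
distinguished by the coefficients of $t^{i-j},\dots,t^{-2j}$ in their
expansions at infinity. Thus there are at most $e^{i+j+1}$ fractions,
and each of them comes from $e-1$ primitive vectors. The claim
follows.

A matrix $\gamma\in\mathcal G$ with $\|\gamma\|=e^j$ has a primitive
row $w$ of norm $e^j$. Given $w$ and its position, there are at most
$e$ possibilities for the other row. We also have
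$$\|\gamma v\|\ge\max\bigl(|w\cdot v|,\,e^{-j}\|v\|\bigr),$$
and the right-hand side equals $e^i\|v\|$ for some $i$ with
$-j\le i\le j$. Therefore
$$\sum_{\gamma\in\Sigma}\frac{\|v\|}{\|\gamma v\|}
\le\sum_{j=0}^D\sum_{i=-j}^j 2e\cdot e^{i+j+2}\cdot e^{-i}
\le 4(2D+1)e^{D+3}.$$
There are $e^{2D}-e^{2D-1}\ge e^{2D-1}$ coprime pairs of monic
polynomials of degree $D$, and each of them is the first row of an
element of $\Sigma$. So $\#(\Sigma)\ge e^{2D-1}$ and
$\sum_\gamma\nu(\gamma)\|\gamma v\|^{-1}\le\kappa\|v\|^{-1}$. By
induction,
$$\sum_{\gamma\in\mathcal G}\nu^{*s}(\gamma)\|\gamma v\|^{-1}
\le\kappa^s\|v\|^{-1}.$$
For a given $\gamma$, let $v$ be a column of $\gamma^{-1}$ with
$\|v\|=\|\gamma\|$. Then $\|\gamma v\|=1$, and the lemma follows by
keeping only the term $\gamma$.
\end{proof}

Let $F=E(u)$ and $q=\#(F)$. Let $P\in E[t]$ be the minimal polynomial
of $u$, so that $|P|=q$. We write $\mathcal G(P)$ for the kernel of
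$\mathcal G\to\SL_2(F)$.

\begin{lem}
\label{congruence}
The sum of $\|\gamma\|^{-1}$ over all $\gamma\in\mathcal G(P)$ with
$\|\gamma\|\le q^3$ is $\ll q^{3/100}$.
\end{lem}

\begin{proof}
Every $\gamma\ne 1$ in $\mathcal G(P)$ has norm at least $q$. Let $X$
be a power of $e$ with $q\le X\le q^3$. Let us count the matrices
$$\gamma=\begin{pmatrix}1+Pa&Pb\\ Pb'&1+Pa'\end{pmatrix}
\in\mathcal G(P),\qquad\|\gamma\|\le X.$$
The polynomials $a,a',b,b'$ have absolute value at most $X/q$. The
condition $\det\gamma=1$ says that $a+a'=Ph$, where $h=bb'-aa'$. In
particular, $|h|\le X/q^2$. So there are $\ll(X/q)(1+X/q^2)\ll X$
choices for the pair $(a,h)$, and each choice determines $a'$ and
$bb'$.

If $bb'\ne 0$, the divisor bound leaves $\ll X^{1/100}$ choices for
$(b,b')$. If $bb'=0$, then $(1+Pa)(1+Pa')=1$, so $a=a'=0$, and there
are $\ll X/q$ such matrices. The total number of matrices is therefore
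$\ll X^{1+1/100}$. Those of norm exactly $X$ contribute
$\ll X^{1/100}$ to our sum. It remains to sum over $X$ and to add $1$
for the identity.
\end{proof}

\begin{proof}[Proof of Lemma \ref{gap}]
Since $\Sigma=\Sigma^{-1}$, the operator $T$ is self-adjoint in every
unitary representation of $\SL_2(F)$. Assume that $q^3\ge B^2$, and
let $s$ be the largest even integer with $B^s\le q^3$. Then
$\nu^{*s}$ is supported on matrices of norm at most $q^3$, and
$\kappa^s\le B^{-9s/10}\ll q^{-27/10}$. By Lemmas \ref{decay} and
\ref{congruence}, the trace of $T^s$ in the regular representation of
$\SL_2(F)$ is
$$\#(\SL_2(F))\cdot\nu^{*s}(\mathcal G(P))
\ll q^3\cdot q^{-27/10}\cdot q^{3/100}=q^{33/100}.$$

The functions on $\PP^1(F)$ with sum zero form the Steinberg
representation $\St$ of $\SL_2(F)$. It has dimension $q$, and it is
irreducible because the action on $\PP^1(F)$ is doubly transitive. So
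it occurs $q$ times in the regular representation. Let $\rho$ be the
norm of $T$ on $\St$. As $s$ is even, all eigenvalues of $T^s$ are
nonnegative, and we get $q\rho^s\ll q^{33/100}$. For sufficiently
large $q$ this implies
$$\rho^s\le q^{-3/5}\le B^{-s/5}.$$
Hence $\rho\le B^{-1/5}\le 1/2$.
\end{proof}

\section{Complements to \cite{CC}}

Together with the theorem of Chenevier and Clozel, Theorem \ref{main}
describes the decomposition groups of all primes in $G_S$.

\begin{thm}
Let $S$ be a finite set of at least two primes and let $v$ be an
arbitrary prime. Then the kernel of $\Gal(\bar{\Q}_v/\Q_v)\to G_S$ is
trivial if $v\in S$, and is the inertia group if $v\notin S$.
\end{thm}

\begin{proof}
The first case is the main theorem of \cite{CC}. The second is Theorem
\ref{main}.
\end{proof}

The statement about primes outside $S$ extends to an arbitrary base.

\begin{thm}
\label{schemes}
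Let $X$ be a connected scheme on which two distinct primes $p$ and
$p'$ are invertible. Let $F$ be a finite field and $x:\Spec F\to X$ a
morphism. Then the induced homomorphism
$\hat{\Z}=\pi_1(\Spec F)\to\pi_1(X)$ of \'etale fundamental groups is
injective.
\end{thm}

\begin{proof}
Put $S=\{p,p'\}$. The characteristic $\ell$ of $F$ does not belong to
$S$. The composition of our homomorphism with
$\pi_1(X)\to\pi_1(\Spec\Z[1/pp'])=G_S$ is the restriction of
$\Gal(\bar{\F}_\ell/\F_\ell)\to G_S$ to an open subgroup. It is
injective by Theorem \ref{main}.
\end{proof}

\begin{ex}
Let $K$ be a number field. Let $S$ be a set of places of $K$ that
contains the archimedean places and all places above two distinct
rational primes, and let $K_S$ be the maximal extension of $K$
unramified outside $S$. Let us apply Theorem \ref{schemes} to the
spectrum of the ring of $S$-integers. We find that for every place
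$v\notin S$ the compositum of $K_S$ and $K_v$ is the maximal
unramified extension of $K_v$.
\end{ex}

\end{document}
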